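\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\makeatletter\let\c@equation\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\renewcommand{\qedsymbol}{q.e.d.}
\newcommand{\R}{\mathbb{R}}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
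\DeclareMathOperator{\av}{av}

\begin{document}
\title{Ricci Pinching and Curvature Decay on Open Manifolds of
Nonnegative Sectional Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Hamilton's Ricci pinching conjecture for manifolds of
nonnegative sectional curvature in every dimension $m\ge3$: if such a
manifold is complete and $\Ric\ge\varepsilon\scal\cdot g$ for some
$\varepsilon>0$, then it is compact or flat. No upper curvature bound
and no volume growth condition is assumed.

We also prove the Riemannian version of Ni's optimal gap theorem: a
complete manifold of nonnegative sectional curvature is flat if the
average of its scalar curvature over $r$-balls about a fixed point is
$o(r^{-2})$.

The main tools are a count of geodesics of index zero and one, and the
Bochner method on manifolds with boundary, applied to forms which are
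constructed in a symmetric metric of the same bilipschitz class.
\end{abstract}

\section{Introduction}

This paper is about the way in which curvature can decay on a complete
non-compact manifold of nonnegative sectional curvature. Far out, such
a manifold has little Ricci curvature in the radial direction. We ask
whether the other directions can nevertheless stay comparable to the
radial one.

\begin{definition}
A Riemannian manifold is {\em Ricci pinched} if
$\Ric\ge\varepsilon\scal\cdot g\ge0$ for a constant $\varepsilon>0$.
\end{definition}

Hamilton proved that a complete strictly convex hypersurface with
pinched second fundamental form is compact \cite{Ham}. He conjectured
the intrinsic analogue for Ricci pinched $3$-manifolds, and the same
question is posed in all dimensions $m\ge3$ (compare \cite{CLN,DSS2}).
We answer it for nonnegative sectional curvature.

\begin{theorem}\label{main}
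Let $M$ be a complete connected Riemannian manifold of dimension
$m\ge3$ with nonnegative sectional curvature. If $M$ is Ricci pinched,
then $M$ is compact or flat.
\end{theorem}

For $m=3$ and bounded curvature this is the theorem of Chen and Zhu
\cite{CZ}. In that dimension the additional hypotheses, including the
sign of the sectional curvature, were removed by Lott \cite{Lott24},
Deruelle, Schulze and Simon \cite{DSS1}, and Lee and Topping
\cite{LT1}. Huisken and Koerber \cite{HK} gave another proof. The
higher-dimensional results of Ni and Wu \cite{NW}, Brendle and Schoen
\cite{BS}, Lee and Topping \cite{LT2}, and Deruelle, Schulze and Simon
\cite{DSS2} use the Ricci flow. They assume pinching in a cone which
this flow preserves, the weakest such assumption being PIC1 pinching.
For $m\ge4$ the hypotheses of Theorem \ref{main} do not imply this
assumption, and as far as I know the theorem is new in each of these
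dimensions.

The proof rests on a gap theorem which does not involve pinching.

\begin{theorem}\label{gap}
Let $M$ be complete and connected with nonnegative sectional curvature.
If for some $p\in M$
\[ \liminf_{r\to\infty}\ \frac{r^2}{\vol B(p,r)}\int_{B(p,r)}\scal=0,\]
then $M$ is flat.
\end{theorem}

Ni \cite{Ni} proved flatness from $o(r^{-2})$ average decay for
K\"ahler manifolds of nonnegative bisectional curvature. The Riemannian
gap theorems of Greene and Wu \cite{GW82} and Drees \cite{Dre} assume
pointwise decay. The one of Chan and Lee \cite{CL} uses averages, but
assumes nonnegative complex sectional curvature. Rounded cones over
spheres of radius slightly less than $1$ show that $0$ cannot be
replaced by any positive constant in Theorem \ref{gap}.

The passage from Theorem \ref{gap} to Theorem \ref{main} follows an
idea of Schick \cite[Section 6]{Sch}, who builds on work of Roe. He
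works with two bilipschitz metrics, of which one has the symmetry and
the other has the sign of the curvature. Forms are obtained in the
first metric and projected to coclosed forms of the second. There the
Weitzenb\"ock formula, with its boundary term, makes them almost
parallel. In \cite{Sch} the symmetry is a cocompact group which is
given in advance. Here it is a torus acting on the collapsed end of
$M$, and the symmetric metric has to be constructed. This is made
possible by the following result.

\begin{theorem} (compare Theorem \ref{smooth})\\
On a complete manifold of nonnegative sectional curvature, consider an
open set on which the averages of $r^2\scal$ over $r$-balls are
sufficiently small. There the metric is bilipschitz, with constant
close to $1$, to a metric whose curvature is bounded by $Cr^{-2}$.
\end{theorem}

Several ingredients have precedents. Counting geodesics by the area
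formula goes back to Berger and Bott \cite{BB}, and short homotopies to
Gromov \cite{Gro}. Cabezas-Rivas and Wilking have announced in lectures
an almost flat manifold theorem with $L^1$ curvature bounds, which is
closely related to Theorem \ref{smooth}. I do not know their proof.
Smoothing through an embedding into $L^2$ is due to Abresch \cite{Abr}
(see also \cite{Yam}), and fitting a submanifold to an almost flat set
is in the spirit of \cite{FIKLN}. Petrunin \cite{Pet} and Lebedeva and
Petrunin \cite{LP} apply Bochner's formula to semiconcave functions.
Section \ref{sec_sphere} uses the method of Petrunin, Rong and
Tuschmann \cite{PRT} for collapsed $2$-connected manifolds; for small
eigenvalues under collapse see \cite{Lott02}.

\subsection{Organization of the paper}
Section \ref{sec_not} fixes conventions and records two elementary
lemmas.

In Section \ref{sec_count} we count geodesics and prove Theorem
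\ref{gap}. Section \ref{sec_smooth} uses the same count to construct
local covers and metrics of bounded curvature.

Section \ref{sec_weitz} contains the integral estimates which follow
from Ricci pinching. Section \ref{sec_sphere} studies $1$-forms on
collapsed spheres.

Theorem \ref{main} is proved in Section \ref{sec_proof}.

\section{Notation}\label{sec_not}

\begin{convention}
Throughout, $M$ is complete, connected and non-compact, of dimension
$m$, and has nonnegative sectional curvature. Thus
$0\le\Ric\le\scal\cdot g$. Positive constants $c,C$ may change from
line to line. They do not depend on the radii under discussion, on
their ratios, or on the index of a sequence, unless we say so. The
symbol $\Psi$ denotes a quantity which tends to $0$ with the small
parameters of the argument. We write $\Delta=\tr\Hess$ on functions,
and $\omega_m$ is the volume of the Euclidean unit ball.
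\end{convention}

\begin{definition}
Let $\av_XF$ be the average of $F$ over $X$. Fix $p\in M$ and set
\begin{gather*}
\rho=d(p,\cdot),\qquad A(s,t)=\{s<\rho<t\},\qquad
\Theta(x,r)=r^2\av_{B(x,r)}\scal,\\
V(r)=\vol B(p,r),\qquad v(r)=r^{-m}V(r),\qquad
S(r)=\int_{B(p,r)}\scal .
\end{gather*}
We use the Bishop--Gromov inequality without further mention. A
function is {\em $\kappa$-concave} if its second derivative along unit
speed geodesics is at most $\kappa$, in the sense of distributions.
\end{definition}

The function $\rho^2/2$ is $1$-concave. Let $b$ be the supremum of the
Busemann functions $\lim_t(t-d(\cdot,\gamma(t)))$ of the rays $\gamma$
from $p$. It is convex and $1$-Lipschitz, with $b(p)=0$ \cite{CG}.

\begin{lemma}\label{bus}
At infinity, $b/\rho\to1$ and $\abs{\nabla b-\nabla\rho}\to0$. The
second statement holds for all choices of generalized gradients.
\end{lemma}
\begin{proof}
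If $x_j\to\infty$, segments from $p$ to $x_j$ subconverge to a ray.
If $\theta_j\to0$ are their angles with this ray, Toponogov's theorem
gives $b(x_j)\ge\rho(x_j)\cos\theta_j$. Next let $\xi$ be a subgradient
of $b$ at $x$, and $w$ the unit initial vector of a segment from $x$ to
$p$. By convexity $\langle\xi,w\rangle\le-b(x)/\rho(x)$. Hence
$\abs{\xi+w}^2\le2-2b(x)/\rho(x)$.
\end{proof}

\begin{convention}\label{conv}
On a compact set, Riemannian convolution \cite{GW79} approximates a
$\kappa$-concave function uniformly by smooth
$(\kappa+\vartheta)$-concave functions. Their gradients are
$\vartheta$-close to convex combinations of nearby generalized
gradients. When we need smoothness of $b$ or $\rho$, we use such
approximations on a sufficiently large compact set, keep the names, and
choose $\vartheta>0$ last. Lemma \ref{bus} remains valid. The gradient
flow of a $\kappa$-concave function is $e^{\kappa t}$-Lipschitz.
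Therefore, for the times $t\ge0$ which occur, we may assume that the
flow of $-b$ is $2$-Lipschitz and that the flow of $\rho^2/2$ is
$2e^t$-Lipschitz.
\end{convention}

\begin{lemma}\label{aver}
Let $\pi:\hat M\to M$ be a local isometry with $\pi(\hat x)=x$, and let
the closed $3r$-ball about $\hat x$ be compact. Then for $F\ge0$
\[ \av_{B(\hat x,r)}F\circ\pi\le3^m\av_{B(x,r)}F
\le9^m\av_{B(\hat x,3r)}F\circ\pi .\]
\end{lemma}
\begin{proof}
Let $N$ be the largest number of preimages in $B(\hat x,r)$ of a point
of $M$. By path lifting, every point of $B(x,r)$ has at least $N$
preimages in $B(\hat x,3r)$. So
$\int_{B(\hat x,r)}F\circ\pi\le N\int_{B(x,r)}F\le
\int_{B(\hat x,3r)}F\circ\pi$. Apply this to $F$ and to $1$.
\end{proof}

\section{Counting geodesics}\label{sec_count}

In this section we bound volumes from below in terms of the integral of
the scalar curvature. This works because the Jacobian of a geodesic of
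index one is at most linear in the curvature.

For $w\in T_xM$ let $\gamma(t)=\exp(tw)$, $0\le t\le1$. Let $J(w)$ be
the determinant of $d\exp_x$ at $w$, in a parallel frame. Set
\[ k(w)=\int_0^1t(1-t)\Ric(\gamma',\gamma')\,dt,\qquad
I(x,L)=\int_{\abs w\le L}k(w)\,dw .\]

\begin{lemma}\label{jac}
If $k(w)<1$, then $\gamma$ has index $0$ and $J(w)\ge1-k(w)$. If
$\gamma$ has index $1$, then $\abs{J(w)}\le k(w)$.
\end{lemma}
\begin{proof}
Let $R(t)\ge0$ be the Jacobi operator along $\gamma$. On
$H^1_0([0,1],\R^m)$ with the squared norm $\int\abs{u'}^2$, the index
form is $1-K$, where $\langle Ku,u\rangle=\int\langle Ru,u\rangle$. The
nonzero eigenvalues $\kappa_1\ge\kappa_2\ge\dots$ of $K$ are positive.
They are those of the operator on $L^2$ with kernel
$(t(1-s)-(t-s)_+)R(s)$. Hence $\sum\kappa_j=k(w)$.

We recall the Gelfand--Yaglom formula $J(w)=\prod(1-\kappa_j)$. The
Volterra operator $W$ with kernel $(t-s)_+R(s)$ is of trace class, and
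$\det(1+W)=1$. The matrix $Y=(1+W)^{-1}(t\cdot1)$ solves $Y''=-RY$ with
$Y(0)=0$ and $Y'(0)=1$. The remaining part of the kernel has rank at
most $m$, so
\[ \prod(1-\kappa_j)=\det\Bigl(1-\int_0^1(1-s)R(s)Y(s)\,ds\Bigr)
=\det Y(1)=J(w).\]
If $k(w)<1$, all $\kappa_j$ are less than $1$ and the product is at
least $1-\sum\kappa_j$. If the index is $1$, then
$\kappa_1>1\ge\kappa_2$, and $\abs{J(w)}\le\kappa_1-1$.
\end{proof}

\begin{definition}
Two paths are {\em $L$-homotopic} if they are homotopic, with fixed
ends, through paths of length at most $L$. A loop is {\em $L$-null} if
it is $L$-homotopic to a constant loop. For $L\le L'$, let
$n(x,y;L,L')$ be the number of $L'$-homotopy classes of paths from $x$
to $y$ which contain a path of length at most $L$.
\end{definition}

\begin{proposition}\label{count}
For $L\le L'$ and $x\in M$,
\begin{align}
\int_Mn(x,y;L,L')\,dy&\ge\omega_mL^m-2I(x,L'),\label{many}\\
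\int_M\bigl(n(x,y;L,L)-n(x,y;L,L')\bigr)\,dy&\le I(x,L').\label{few}
\end{align}
Moreover, for $0<s\le L$ there is $x_0\in B(x,s)$ with
\begin{equation}\label{liou}
I(x_0,L)\le C(L/s)^mL^m\,\Theta(x,2L).
\end{equation}
\end{proposition}
\begin{proof}
Let $N_j(y,L)$ be the number of geodesics from $x$ to $y$ of index $j$
and length at most $L$. The area formula and Lemma \ref{jac} give
\[ \int N_0(y,L)\,dy\ge\omega_mL^m-I(x,L),\qquad
\int N_1(y,L)\,dy\le I(x,L).\]
The $L$-homotopy classes are the components of the space of paths of
energy at most $L^2$, as one sees by passing to broken geodesics of
constant speed. For almost every $y$ this space has the homotopy type
of a complex with one $j$-cell for each geodesic of index $j$, and
increasing $L$ attaches further cells \cite{Mil}. A $1$-cell joins at
most two components. Therefore
\begin{align*}
n(x,y;L,L')&\ge N_0(y,L)-N_1(y,L'),\\
n(x,y;L,L')&\ge n(x,y;L,L)-N_1(y,L').
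\end{align*}
Integration gives \eqref{many} and \eqref{few}. The geodesic flow
preserves the Liouville measure, so
$\int_{B(x,s)}I(z,L)\,dz\le\omega_mL^{m+2}\int_{B(x,2L)}\scal$. This
implies \eqref{liou}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
The compact case is trivial. By Lemma \ref{aver} we may assume that $M$
is simply connected.

We claim that for large $r$ every loop of length at most $2r$ in
$B(p,2r)$ is $15r$-null. Choose $r_0$ with $\abs{\nabla b}^2\ge1/2$
outside the compact set $K=\{b\le r_0\}$. In time $4r$, the gradient
flow of $-b$ moves the loop into $K$. Its length stays at most $4r$,
and its base point travels at most $5r$. A loop of length $\ell$ in $K$
is $(\ell+C_0)$-null, where $C_0$ depends only on $K$. To see this, cut
it into arcs of length at most $1$, join the cut points to the base
point by segments, and contract the resulting triangles one after the
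other. They have bounded length and lie in a fixed compact set, so by
the Arzel\`a--Ascoli theorem they contract through loops of uniformly
bounded length. The claim follows.

Thus $n(x,y;r,16r)\le1$ for $x\in B(p,r)$, and this number is $0$ if
$d(x,y)>r$. Fix $0<a<1$. By \eqref{many} and \eqref{liou} there is
$x_0\in B(p,ar)$ with
\[ V((1+a)r)\ge\vol B(x_0,r)\ge
\bigl(\omega_m-Ca^{-m}\Theta(p,32r)\bigr)r^m .\]
Let $r\to\infty$ along a sequence with $\Theta(p,32r)\to0$, and then
let $a\to0$. We get $\lim v(r)=\omega_m$. By the equality case of
Bishop's inequality, $M$ is Euclidean.
\end{proof}

\section{Bilipschitz metrics of bounded curvature}\label{sec_smooth}

We first unwrap $M$ near a point where $\Theta$ is small. A single loop
which obstructs this would, by composition with all short paths,
produce more geodesics of index one than Proposition \ref{count}
allows.

\begin{proposition}\label{cover}
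Let $\delta$ be sufficiently small, depending only on $m$. To every
$x\in M$ with $\Theta(x,100)\le\delta$ one can assign a pointed
Riemannian manifold $(\hat B_x,\hat x)$ and a local isometry
$\pi_x:(\hat B_x,\hat x)\to(M,x)$ so that:
\begin{enumerate}
\item closed balls about $\hat x$ of radius less than $2$ are compact;
\item $\vol B(\hat x,1)\ge(1-\Psi)\omega_m$, where $\Psi\to0$ as
$\delta\to0$;
\item if $z\in B(\hat x,1)$ and $x'=\pi_x(z)$ also satisfies
$\Theta(x',100)\le\delta$, then $B(\hat x',1)\subset\hat B_{x'}$ and
$B(z,1)\subset\hat B_x$ are isometric over $M$, as pointed Riemannian
manifolds.
\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{liou} there is $x_0$ with $I(x_0,50)\le C\sqrt\delta$ which
is joined to $x$ by a path $e$ of length at most $\delta^{1/2m}$.

We claim that a loop $a$ at $x$ of length at most $4$ which is
$30$-null is $10$-null. Suppose not, and conjugate $a$ by $e$ to a loop
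$a_0$ at $x_0$. It has length at most $6$, and it is $32$-null but not
$8$-null. For every path $w$ from $x_0$ of length at most $1$, the
paths $a_0w$ and $w$ are then $50$-homotopic but not $7$-homotopic.
Hence
\[ n(x_0,y;7,7)-n(x_0,y;7,50)\ge n(x_0,y;1,50)\qquad\text{for all }y.\]
Now \eqref{many} and \eqref{few} give $3I(x_0,50)\ge\omega_m$, which is
false for small $\delta$.

Call two paths $c,c'$ from $x$ of length less than $2$ equivalent if
they have the same endpoint and $c\,c'^{-1}$ is $30$-null. By the
claim, this loop is then $10$-null, so the relation is transitive. Let
$\hat B_x$ be the set of classes and $\pi_x$ the endpoint map.
Appending the same short segment to two paths preserves both
equivalence and inequivalence. Appending short segments therefore
defines charts, in which $\hat B_x$ is a Hausdorff manifold and $\pi_x$
is a local diffeomorphism. We pull back the metric.

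Every path from $x$ of length less than $2$ lifts. This gives (1).
Paths from $x_0$ of length at most $1$ which are not $50$-homotopic
define, after composition with $e$, different points of $\hat B_x$. So
(2) follows from \eqref{many}. For (3), compose paths from $x'$ with a
path of length less than $1$ which represents $z$. By the claim,
applied at $x$ and at $x'$, this map is well defined and injective. By
path lifting it is onto $B(z,1)$.
\end{proof}

We call the manifolds $\hat B_x$, and their rescaled versions, {\em
local covers}. We use the following standard local consequences of (1),
(2) and nonnegative curvature \cite{BGP,Col}. The ball $B(\hat x,1/10)$
is $\Psi$-close to a Euclidean ball in the measured Gromov--Hausdorff
sense. Toponogov's theorem holds in it. Distance coordinates give a
bilipschitz chart on a ball of definite radius, with constant tending
to $1$ as $\delta$ and the radius tend to $0$.

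\begin{theorem}\label{smooth}
For $\eta>0$ there are constants $\delta>0$ and $C_j$, depending only
on $\eta$ and $m$, with the following property. If $U\subset M$ is open
and $\Theta(x,r)\le\delta$ for all $x\in U$, then $U$ carries a smooth
metric $g'$ with
\[ (1+\eta)^{-1}g\le g'\le(1+\eta)g,\qquad
\abs{\nabla^jR(g')}\le C_jr^{-2-j}\quad(j\ge0).\]
\end{theorem}
\begin{proof}
Scale so that $r=100$. We choose a small $\sigma>0$, and then a much
smaller $\delta$. Fix a smooth function $\varphi\ge0$ on $[0,\infty)$
which is constant near $0$, is supported in $[0,1/100]$, and satisfies
$\int_{\R^m}\varphi'(\abs y)^2dy=m$. For $x\in U$ define
\[ F:B(\hat x,1/2)\to H=L^2(\hat B_x),\qquad
F(z)=\varphi(d(z,\cdot)).\]
Since cut loci have measure zero, $F$ is $C^1$.

Let $y\mapsto\bar y\in\R^m$ be a Gromov--Hausdorff approximation.
Choose points $a_j$ with $\bar a_j$ close to $e_j/20$, and use the
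distance coordinates $u_j(z)=d(a_j,\hat x)-d(a_j,z)$. Let
$z\in B(\hat x,10\sigma)$. Every segment of definite length from $z$
has an almost opposite one. By Toponogov's theorem, angles between such
segments are therefore $\Psi$-close to the Euclidean angles. Hence
\[ dF_z(w)(y)=-\varphi'(\abs{\bar y})
\Bigl\langle du(w),\frac{\bar y}{\abs{\bar y}}\Bigr\rangle
+O(\Psi)\abs w .\]
By volume convergence, $dF=L\circ du+O(\Psi)$ on $B(\hat x,10\sigma)$
for a linear isometric embedding $L:\R^m\to H$. Comparison with the
Euclidean map $F$ shows that points outside this ball are mapped
outside $B(F(\hat x),6\sigma)$. So in $B(F(\hat x),5\sigma)$, rescaled
by $1/\sigma$, the measure $F_*\vol$ arises from Lebesgue measure on
the plane $E=F(\hat x)+L\R^m$ by moving points by at most $\Psi$ and
changing the density by at most $\Psi$.

Fix a smooth function $\chi$ which is positive on $[0,1)$ and zero on
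$[1,\infty)$. Let $\xi\in B(F(\hat x),3\sigma)$ have distance less than
$\sigma/2$ from the image of $F$. Let $\mu(\xi)$ and $Q(\xi)$ be the
mean and the covariance operator of $F$ for the probability measure
proportional to $\chi(\norm{\xi-F(z)}^2/\sigma^2)\,dz$. Let $\Pi(\xi)$
be the spectral projection of $Q(\xi)$ for its $m$ largest eigenvalues.
Set
\[ \Sigma=\{\xi;\ (1-\Pi(\xi))(\xi-\mu(\xi))=0\}.\]
For Lebesgue measure on $E$, the map $\mu$ is the orthogonal projection
onto $E$, and $Q$ is a positive multiple of the projection onto
$L\R^m$. After rescaling, our $\mu$, $Q$ and $\Pi$ are $C^2$-close to
these models and have bounded derivatives of every order, because
derivatives fall only on $\chi$. The equation of $\Sigma$ takes values
in $\ker\Pi(\xi)$, which projects isomorphically onto $(L\R^m)^\perp$.
By the implicit function theorem, $\Sigma$ is thus near $F(\hat x)$ a
graph over $E$. At scale $\sigma$ this graph is $C^2$-small and has
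bounded derivatives of every order.

Let $q$ be the nearest point projection to $\Sigma$. Near $\hat x$, the
map $q\circ F$ is a $C^1$ local diffeomorphism whose differential is
$\Psi$-close to an isometry. Pull back the smooth structure and the
metric of $\Sigma$ to a neighbourhood of $x$. The definitions of $F$
and $\Sigma$ involve only distances and volumes in the local cover. So
by Proposition \ref{cover}(3) these structures agree on overlaps. We
obtain a metric with the required bounds, which is smooth in a smooth
structure on $U$ that is $C^1$-compatible with the given one. Finally,
approximate the identity in the fine $C^1$-topology by a diffeomorphism
between the two structures, and pull back the metric.
\end{proof}

\section{Ricci pinching and the Weitzenb\"ock formula}\label{sec_weitz}

In this section $\Ric\ge\varepsilon\scal\cdot g$ and $m\ge3$. Constants
may depend on $\varepsilon$. For smooth functions $f,h$ set
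$T_h=\Delta h\cdot g-\Hess h$. The Weitzenb\"ock formula for $dh$,
paired with $df$, reads
\begin{equation}\label{mixed}
\dv(T_h\nabla f)=\langle T_h,\Hess f\rangle-\Ric(\nabla f,\nabla h).
\end{equation}

\begin{lemma}\label{pair}
Let $B(x,3s)$ be a relatively compact ball in $M$ or in a local cover.
Suppose $f,h$ are smooth and $\kappa$-concave on it, where
$\kappa\ge0$, with $1/2\le\abs{\nabla f}\le2$ and
$\abs{\nabla f+\nabla h}\le\eta\le\varepsilon/16$. Then
\[ \Theta(x,s)\le C(1+\kappa s)(\kappa s+\eta).\]
\end{lemma}
\begin{proof}
The tensors $P=\kappa g-\Hess f$ and $Q=\kappa g-\Hess h$ are
nonnegative, and $\tr(P+Q)=2m\kappa-\Delta(f+h)$. Integration against a
cutoff function gives
\[ \av_{B(x,2s)}\tr(P+Q)\le C(\kappa+\eta/s).\]
Since $\tr P\tr Q\ge\langle P,Q\rangle$, we have
$\langle T_h,\Hess f\rangle\ge-(m-1)\kappa\tr(P+Q)$. Moreover
$-\Ric(\nabla f,\nabla h)\ge(\varepsilon/4-2\eta)\scal$. So
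\eqref{mixed} yields
\[ \tfrac\varepsilon8\scal\le\dv(T_h\nabla f)+(m-1)\kappa\tr(P+Q).\]
Integrate against a cutoff function supported in $B(x,2s)$, and use
$\abs{T_h\nabla f}\le C(\kappa+\tr Q)$.
\end{proof}

Take $f=\rho$ and $h=-b$. By Lemma \ref{bus} we obtain:

\begin{corollary}\label{decay}
As $x\to\infty$, we have $\Theta(x,s)\le Cs/\rho(x)+o(1)$, uniformly
for $s\le\rho(x)/6$. In particular, $S(2r)-S(r)\le CV(r)/r^2$ for large
$r$.
\end{corollary}

\begin{proposition}\label{poly}
If $M$ is not flat, then $v(r)\le Cr^{-c}$ for large $r$, with
constants depending on $M$.
\end{proposition}
\begin{proof}
We first show that for large $r$
\begin{equation}\label{tail}
\int_{\{\rho>2r\}}\rho^{2-m}\scal\le Cv(r).
\end{equation}
Let $R>2r$. Let $\zeta$ be the piecewise linear function which is $1$
on $[2r,R]$ and $0$ outside $[r,2R]$. Use \eqref{mixed} with $h=b$ and
$f=\rho^2/2$. Since $T_b\ge0$ and $\Hess f\le g$, we have
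$\langle T_b,\Hess f\rangle\le(m-1)\Delta b$. Multiply by
$\zeta(\rho)\rho^{1-m}$ and integrate by parts. Two terms containing
$\Delta b$ cancel, and we get
\begin{multline*}
\int\zeta\rho^{2-m}\Ric(\nabla\rho,\nabla b)\le
(m-1)\int\zeta\rho^{1-m}\Hess b(\nabla\rho,\nabla\rho)\\
+\int\zeta'\rho^{2-m}T_b(\nabla\rho,\nabla\rho)+O(\vartheta).
\end{multline*}
Here $b$ is smoothed as in \ref{conv}, while the smoothing of $f$ has
been removed after integrating by parts. For fixed $r$ and $R$ the
error is $O(\vartheta)$, because the trace of $g-\Hess f$ has bounded
integral.

For large $r$, the left hand side is at least
$\frac\varepsilon2\int\zeta\rho^{2-m}\scal$. Up to $O(\vartheta)$, the
last integral is at most $Cr^{1-m}\int_{B(p,2r)}\Delta b\le Cv(r)$. For
the remaining integral, write the volume element in polar coordinates
as $j(\theta,t)t^{m-1}dt\,d\theta$, with $j=0$ beyond the cut locus.
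Then $j$ is nonincreasing in $t$. Along each segment from $p$, the
function $b$ is convex and $1$-Lipschitz. So, up to $O(\vartheta)$,
this integral is at most $2\int j(\theta,r)\,d\theta\le2m\,v(r)$. Let
$\vartheta\to0$ and then $R\to\infty$ to obtain \eqref{tail}.

By Theorem \ref{gap}, $v(r)\le Cr^{2-m}S(r)$ for large $r$. Put
\[ G(r)=(m-2)\int_r^\infty t^{1-m}S(t)\,dt
=r^{2-m}S(r)+\int_{\{\rho>r\}}\rho^{2-m}\scal .\]
By \eqref{tail}, $G(r)\le Cr^{2-m}S(r)\le-CrG'(r)$. Hence
$G(r)\le Cr^{-c}$. Since $v\le CG$, the proposition follows.
\end{proof}

\section{One-forms on collapsed spheres}\label{sec_sphere}

The next statement is proved with a symmetric metric. Up to the
constants, its conclusion depends only on the bilipschitz class.

\begin{proposition}\label{sphere}
Fix $l\ge3$, and fix bounds for the diameter, for the curvature and for
each of its derivatives. There are constants $c,C$ such that every
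closed Riemannian homotopy $l$-sphere $Z$ with these bounds and with
$\vol Z\le c$ has the following properties.
\begin{enumerate}
\item For every $1$-form $\alpha$ there is a function $u$ with
$\norm{\alpha-du}_\infty\le C\norm{d\alpha}_\infty/\vol Z$.
\item There is a $1$-form $\alpha$ with
$\norm{d\alpha}_\infty\le C\vol Z$ and $\av_Z\abs{\alpha-du}^2\ge c$
for all functions $u$.
\end{enumerate}
\end{proposition}
\begin{proof}
It suffices to find such constants along a subsequence of any given
sequence $Z_i$ with $\vol Z_i\to0$. Let $G=\mathrm{Spin}(l)$, and let
$P_i\to Z_i$ be the spin frame bundle. It is $2$-connected.

We use the equivariant fibration theorem and the invariant metrics of
Fukaya \cite{Fuk} and of Cheeger, Fukaya and Gromov \cite{CFG} (compare
\cite{PRT}). Along a subsequence, $P_i$ fibres $G$-equivariantly over a
fixed closed Riemannian $G$-manifold $Y$, with infranil fibres and
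affine structure group. Here $Y$ is simply connected, and the
fundamental group of the fibre is $\pi_2(Y)$. So the fibre is a torus
$T$, and $\pi:P_i\to Y$ is a principal $T$-bundle whose action commutes
with $G$. The cited results provide $G\times T$-invariant metrics,
uniformly bilipschitz to the canonical ones, with these properties:
\begin{itemize}
\item the $T$-orbits have diameter tending to $0$ and bounded second
fundamental form;
\item the quotient metrics are uniformly bilipschitz to that of $Y$;
\item the connection $\theta$ orthogonal to the orbits has bounded
curvature $d\theta=\pi^*\Omega$.
\end{itemize}
All orbits induce uniformly comparable norms on the Lie algebra
$\mathfrak t$. We use one of them and drop the index $i$. Consider
\[ e:\mathfrak t^*\to H^2(Y;\R),\qquad e(\chi)=[\chi\circ\Omega].\]
Its norm is bounded. Since $P$ is $2$-connected, $e$ maps the weight
lattice onto the integral lattice. So $\abs{\det e}$ is comparable to
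$\vol T$, and hence to $\vol Z$.

Let $\omega_\chi$ be the harmonic representative of $e(\chi)$. It is
$G$-invariant, and $\abs{\omega_\chi}\le C\abs{e(\chi)}$. Add to
$\chi\circ\theta$ the pullback of a $G$-invariant $1$-form on $Y$, to
get a form $\theta_\chi$ with $d\theta_\chi=\pi^*\omega_\chi$. Define
$\mu_\chi:P\to\mathfrak g^*$ by evaluating $\theta_\chi$ on the
fundamental vector fields of $G$. By Cartan's formula,
$\abs{d\mu_\chi}\le C\abs{e(\chi)}$. The mean of $\mu_\chi$ is fixed by
$G$, so it is zero. Therefore
\begin{equation}\label{moment}
\abs{\mu_\chi}+\abs{d\mu_\chi}\le C\abs{e(\chi)}.
\end{equation}

We claim that at most one singular value of $e$ tends to $0$ along any
subsequence. Otherwise $\abs{e(\chi)}=o(1)\abs\chi$ on a plane in
$\mathfrak t^*$. Suppose that $W\in\mathfrak t$ induces a vector field
on $Z$ which has a zero. At some point of $P$ it is then tangent to a
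$G$-orbit, and \eqref{moment} gives $\chi(W)=o(1)\abs\chi\abs W$ for
all $\chi$ in our plane. So no nonzero vector of the dual plane in
$\mathfrak t$, or of a nearby rational plane, has a zero on $Z$. Thus a
$2$-torus acts on $Z$ with finite stabilizers. This is impossible on a
homotopy sphere \cite{Bor}. Consequently the smallest singular value of
$e$ is comparable to $\vol Z$.

For (2), choose a unit vector $\chi$ with $\abs{e(\chi)}\le C\vol Z$.
Let $\phi$ be the Levi-Civita connection form on $P$. The form
$\theta_\chi-\mu_\chi\circ\phi$ is the pullback of a form $\alpha$ on
$Z$, and $\abs{d\alpha}\le C\vol Z$ by \eqref{moment}. Let
$W\in\mathfrak t$ be dual to $\chi$. On $P$ we have $\alpha(W)=1+o(1)$,
while $du(W)$ has mean zero for every $u$. As $\abs W\le C$, this
proves (2).

For (1), suppose $\abs{d\alpha}\le1$ and pull $\alpha$ back to $P$.
Every element of $T$ is the exponential of a short vector. So by
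Cartan's formula, the $T$-average $\alpha'$ differs from $\alpha$ by an
exact form and a bounded form. Write
$\alpha'=\lambda\circ\theta+\pi^*\beta$ with
$\lambda:Y\to\mathfrak t^*$. From $\abs{d\alpha'}\le C$ we get
$\abs{d\lambda}\le C$ and $\abs{\lambda\circ\Omega+d\beta}\le C$. If
$\chi$ is a value of $\lambda$, it follows that $\abs{e(\chi)}\le C$.
Hence $\abs\lambda$ and $\abs{d\beta}$ are at most $C/\vol Z$. On the
fixed simply connected manifold $Y$, the form $\beta$ is then exact up
to a form bounded by $C/\vol Z$. We have found $u$ on $P$ with
$\abs{\alpha-du}\le C/\vol Z$. Average $u$ over $G$.
\end{proof}

\section{Proof of the pinching theorem}\label{sec_proof}

Suppose that $M$ is non-compact, Ricci pinched and not flat. We pass to
the universal cover and assume that $M$ is simply connected. By
Proposition \ref{poly}, $v(r)\le Cr^{-c}$. In five steps we find radii
$r_i\to\infty$ with $\Theta(p,r_i)\to0$. This contradicts Theorem
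\ref{gap}.

\subsubsection*{Step 1: the soul is a point}

Let $N$ be a soul of $M$. It is closed and simply connected \cite{CG},
and there is a Riemannian submersion $M\to N$ \cite{Per}. Take
$x_i\to\infty$. By Corollary \ref{decay},
$\Theta(x_i,\rho(x_i)^{1/2})\to0$. The corresponding local covers have
radii tending to infinity and converge to $\R^m$. Their maps to $N$
subconverge to a submetry $\R^m\to N$. This is a $C^1$ Riemannian
submersion \cite{BG}, and hence a fibre bundle. Its fibre is a
finite-dimensional manifold which is weakly equivalent to the loop
space of $N$. If $\dim N>0$, that loop space has homology in infinitely
many degrees \cite{Ser}. So $N$ is a point.

From now on $p$ is the soul. Then $\rho$ has no critical points except
$p$ \cite{Grove}. All annuli $A(s,t)$ are therefore homotopy equivalent
to $S^{m-1}$, and the inclusions between them are homotopy
equivalences.

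\subsubsection*{Step 2: forms on large annuli}

\begin{lemma}\label{annuli}
We have $m\ge4$. For large $r$ there is a domain $D_r$ with
$A(r/8,8r)\subset D_r\subset A(r/10,10r)$ and with the following
properties.
\begin{enumerate}
\item For every $1$-form $\alpha$ on $D_r$ there is a function $u$ with
$\norm{\alpha-du}_\infty\le Cr\norm{d\alpha}_\infty/v(r)$.
\item There is a $1$-form $\alpha$ on $D_r$ with
$\norm{d\alpha}_\infty\le Cv(r)/r$ and
$\av_{A(r/2,r)}\abs{\alpha-du}^2\ge c$ for all functions $u$.
\end{enumerate}
\end{lemma}
\begin{proof}
Rescale so that $r=1$, and fix a small $\eta$. By Corollary \ref{decay}
and Theorem \ref{smooth}, $A(1/20,20)$ carries a metric $g'$ which is
$(1+\eta)$-close to $g$. The bounds on its curvature and on the
derivatives do not depend on the original radius.

Consider normal coordinates of $g'$ on a ball of small fixed radius
$\ell$. In these coordinates $b$ is $(1+\Psi)$-Lipschitz. Following
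$\pm\nabla b$ from the origin, we find points $y_\pm$ with
$\abs{y_\pm}\le(1+\Psi)\ell/2$ and
$\pm(b(y_\pm)-b(0))\ge(1-\Psi)\ell/2$. We estimate $b(y)$ from below
using $y_+$ and from above using $y_-$. For $s=\sqrt\Psi\,\ell$ and
$\abs y\le2s$, this shows that $b$ differs by $O(\sqrt\Psi\,s)$ from an
affine function of slope $1$. Let $b'$ be the convolution of $b$ at the
fixed scale $s$, taken with the exponential map of $g'$. Then $b'$ is
close to $\rho$, has bounded $g'$-derivatives of every order, and
satisfies $\abs{\nabla b'}\ge1/2$.

Let $Z=\{b'=1\}$. The flow of $\nabla b'/\abs{\nabla b'}^2$ identifies
$D'=\{1/12\le b'\le12\}$ with $Z\times[1/12,12]$, with uniform
bilipschitz constants. Put $D_1=\{1/9\le b'\le9\}$. The inclusions
\[ A(1/8,8)\subset D_1\subset A(1/10,10)\subset D' \]
show that $Z$ is a homotopy $(m-1)$-sphere. In the metric $g'$, its
curvature and the derivatives are bounded. It is connected and is
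covered by a bounded number of small balls lying in $D'$, so its
diameter is bounded too. Its volume is comparable to $v(r)$, which
tends to $0$. For $m=3$ this contradicts the Gauss--Bonnet theorem. For
$m\ge4$ we apply Proposition \ref{sphere}. Statement (1) extends from
$Z$ to $D_1$ by the homotopy formula, and (2) by pullback.
\end{proof}

\subsubsection*{Step 3: extension to a ball}

Fix a large number $\Lambda$. Let $r$ be large, depending on $\Lambda$,
and set $\tau=r/\Lambda$. The constants in this step do not depend on
$\Lambda$.

Follow the gradient flow of $\rho^2/2$ from $x$ for a time which is a
smooth approximation of $\max\{0,\log(r/3\rho(x))\}$. By Lemma
\ref{bus} and Convention \ref{conv}, this defines a map
$\Phi_+:A(\tau/20,8r)\to D_r$ with $\abs{d\Phi_+}\le C\Lambda$ which is
the identity on $A(r/2,8r)$. Take $\alpha$ from Lemma \ref{annuli}(2),
and put $\alpha^*=\Phi_+^*\alpha$. Then
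$\abs{d\alpha^*}\le C\Lambda^2v(r)/r$. By Lemma \ref{annuli}(1),
\begin{equation}\label{inner}
\alpha^*=du+\alpha_\tau\quad\text{on }D_\tau,\qquad
\abs{\alpha_\tau}\le C\Lambda\,v(r)/v(\tau).
\end{equation}

Next follow the gradient flow of $-b$ from $x$ for the time
$b(x)-\tau$. This gives a map $\Phi_-:A(r/2,r)\to D_\tau$. It is
homotopic to the inclusion within $A(\tau/20,8r)$, through maps with
bounded differential and along tracks of length at most $Cr$. By the
homotopy formula, $\alpha-\Phi_-^*\alpha_\tau$ is exact on $A(r/2,r)$
up to a form bounded by $C\Lambda^2v(r)$. This bound tends to $0$. So
Lemma \ref{annuli}(2) and \eqref{inner} force
$\Lambda v(r)/v(\tau)\ge c$. In other words,
$V(r)\ge c\Lambda^{m-1}V(r/\Lambda)$ for all large $r$. As $m\ge4$, we
can fix one $\Lambda$ with $c\Lambda^{m-1}\ge\Lambda^{5/2}$ and
iterate. This gives $V(t)\le C(t/r)^{5/2}V(r)$ for $r_0\le t\le r$.
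Summing the estimate of Corollary \ref{decay} over dyadic annuli, we
obtain
\begin{equation}\label{core}
\limsup_{r\to\infty}\frac{r^2S(ar)}{V(r)}\le C\sqrt a\qquad(0<a<1).
\end{equation}

Let $\Lambda$ again be arbitrary and large. Choose a smooth function
$\chi$ which is $0$ for $\rho\le\tau/2$ and $1$ for $\rho\ge\tau$, with
$\abs{d\chi}\le C/\tau$. Define $\beta_0$ on $B(p,8r)$ to be $\alpha^*$
where $\rho\ge\tau$, to be $d(\chi u)+\chi\alpha_\tau$ on $D_\tau$, and
to be $0$ where $\rho\le\tau/2$. Then
$d\beta_0=d\chi\wedge\alpha_\tau+\chi\,d\alpha^*$, and \eqref{inner}
gives
\[ r^2\av_{B(p,8r)}\abs{d\beta_0}^2\le
C\Lambda^{4-m}\frac{v(r)}{v(r/\Lambda)}+C\Lambda^4v(r)^2 .\]
Proposition \ref{poly} implies
$\liminf_{r\to\infty}v(r)/v(r/\Lambda)\le\Lambda^{-c}$. We can
therefore choose $\Lambda_i\to\infty$, and then $r_i\to\infty$, so that
the right hand side tends to $0$.

Let $M_i=(M,r_i^{-2}g)$, and rescale $b$, $\rho$ and the forms
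accordingly. We have found forms $\beta_{0,i}$ on $B(p,8)\subset M_i$
with
\begin{equation}\label{test}
\av_{B(p,8)}\abs{d\beta_{0,i}}^2\to0,\qquad
\av_{B(p,2)}\abs{\beta_{0,i}-du}^2\ge c\quad\text{for all }u.
\end{equation}

\subsubsection*{Step 4: the Bochner argument}

Consider the compact manifold with boundary
$C_i=\{b\le3\}\subset M_i$, where $b$ is smoothed with error
$\vartheta_i\to0$. It lies between $B(p,2)$ and $B(p,4)$. Let $\nu$ be
its outer unit normal. Solving a Neumann problem, we subtract an exact
form from $\beta_{0,i}$ and obtain a coclosed form $\beta_i$ with
$\beta_i(\nu)=0$. The Weitzenb\"ock formula with boundary term
(\cite[Section 6]{Sch}, \cite{Schw}) says
\begin{equation}\label{boch}
\int_{C_i}\bigl(\abs{\nabla\beta_i}^2+\Ric(\beta_i,\beta_i)\bigr)
+\int_{\partial C_i}\frac{\Hess b(\beta_i,\beta_i)}{\abs{\nabla b}}
=\int_{C_i}\abs{d\beta_{0,i}}^2 .
\end{equation}
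Apply the divergence theorem to $\abs{\beta_i}^2\nabla(\rho^2/2)$. For
$1\le t\le3$ it gives
\[ \int_{\{b=t\}}\abs{\beta_i}^2\le
C\int_{\{b\le t\}}\bigl(\abs{\beta_i}^2+\abs{\nabla\beta_i}^2\bigr).\]
By the coarea formula and Gronwall's lemma,
\[ \int_{C_i}\abs{\beta_i}^2+\int_{\partial C_i}\abs{\beta_i}^2\le
C\int_{B(p,2)}\abs{\beta_i}^2+C\int_{C_i}\abs{\nabla\beta_i}^2 .\]
Normalize so that $\av_{B(p,2)}\abs{\beta_i}^2=1$. By \eqref{test} the
normalizing factors are bounded above. Since $\Hess b\ge-\vartheta_i$,
it follows from \eqref{boch} that
$\av_{C_i}\abs{\nabla\beta_i}^2\to0$. By the Poincar\'e inequality on
balls \cite{Bus}, $\abs{\beta_i}$ tends to $1$ in mean square on
$B(p,2)$.

Finally put $\psi=b-\min b\ge0$. We have
\[ \dv\bigl(\psi\,\beta_i(\nabla b)\,\beta_i\bigr)=
\beta_i(\nabla b)^2+\psi\Hess b(\beta_i,\beta_i)
+\psi\langle\nabla_{\beta_i}\beta_i,\nabla b\rangle .\]
The left hand side has integral zero over $C_i$. Altogether,
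\begin{equation}\label{par}
\av_{B(p,2)}\Bigl(\abs{\nabla\beta_i}^2+(\abs{\beta_i}-1)^2
+\beta_i(\nabla b)^2\Bigr)\to0 .
\end{equation}

\subsubsection*{Step 5: the scalar curvature decays}

Formula \eqref{boch} controls only $\scal\cdot\abs{\beta_i}^2$, and the
curvature might concentrate where $\beta_i$ is small. To exclude this,
we replace $\pm\beta_i$ by differentials of almost concave functions.

\begin{lemma}\label{last}
For every $0<a<1$, the average of $\scal$ over $A(a,1)\subset M_i$
tends to $0$.
\end{lemma}
\begin{proof}
Constants may now depend on $a$. By Corollary \ref{decay}, for large
$i$ all points of $A(a/4,7/4)$ have local covers of one fixed small
scale. In each of them take a concentric ball, of a fixed radius
$100t$, which lies well inside a uniformly bilipschitz Euclidean
coordinate ball.

Consider a sequence of such balls. By Lemma \ref{aver}, \eqref{par}
holds for the lifted forms on the coordinate balls. The Poincar\'e lemma
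in $L^2$ gives smooth functions $u_i$ of mean zero with
$du_i-\beta_i\to0$ in $L^2$. After passing to a subsequence, the
distance functions converge uniformly in the coordinates, and
$u_i\to u$ in $L^2$. Call the limit space $X$. Toponogov's theorem
holds locally in $X$, so its geodesics do not branch. The functions $b$
and $\rho$ have a common limit on $X$, which we call the {\em level}.

\medskip
{\em The function $u$ is $1$-Lipschitz. For each $z$ in the inner half
of $X$ there are points $z_\pm$, of the same level as $z$, with
$d(z,z_\pm)=t$ and $u(z_\pm)=u(z)\pm t$.}

To prove this, note that
\[ F_i=\abs{\nabla\beta_i}+\abs{du_i-\beta_i}
+\bigl|\abs{\beta_i}-1\bigr|+\abs{\beta_i(\nabla b)}+\abs{u_i-u} \]
tends to $0$ in $L^1$. By Liouville's theorem, its integral along a
geodesic and its values at prescribed times tend to $0$ in measure, as
functions of the initial vector. On minimizing vectors the exponential
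map does not increase volume. So for all pairs of points outside a set
of measure $o(1)$, these quantities are $o(1)$ for a segment which
joins the pair. Hence $u$ has a $1$-Lipschitz representative.

For $\eta>0$, consider the vectors $w$ at points $\eta$-close to $z$
which satisfy $\abs{w-\beta_i}<\eta$ and $\abs w\le2$. Their measure is
bounded below independently of $i$. So for one of them the quantities
above are $o(1)$ along $\gamma(s)=\exp(sw)$, $\abs s\le t$. Along this
geodesic, $\abs{\gamma'-\beta_i}\le\eta+o(1)$. Letting $i\to\infty$ and
then $\eta\to0$, the points $\gamma(\pm t)$ subconverge to the required
points $z_\pm$.

\medskip
It follows that $y\mapsto u(y)+d(z,y)^2/2t$ has the minimum $u(z)-t/2$.
It is attained only at $z_-$. Indeed, for any minimizer $y$, the path
from $z_+$ through $z$ to $y$ is a segment of length $2t$, and segments
do not branch.

Say that $\kappa$ is {\em admissible} if the following holds for every
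such convergent sequence and every $z$ in the inner half of $X$ with
level in $(a/2,3/2)$. On some neighbourhood of $z$, and along a
subsequence, $u$ is a uniform limit of $\kappa$-concave functions $f_i$
on the local covers. We allow $\kappa=\infty$, which only requires the
$f_i$ to be continuous and is trivially admissible.

\medskip
{\em If $\kappa$ is admissible, so is $\kappa'=(\kappa^{-1}+t)^{-1}$.}

By Proposition \ref{cover}(3) we may recentre the covers at points
converging to $z$. Near $z$ this changes $u$ only by a constant. The
point $z_-$ has the same level as $z$, so there are $\kappa$-concave
approximations $f_i$ on a compact neighbourhood $K$ of $z_-$. Put
\[ \tilde f_i(x)=\min_{y\in K}\Bigl(f_i(y)+\frac{d(x,y)^2}{2t}\Bigr).\]
Because the minimizer in the limit is unique, for $x$ near $z$ and
large $i$ this minimum is attained in the interior of $K$, and
$\tilde f_i+t/2\to u$ uniformly near $z$.

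Let $\gamma:[0,t]\to\hat B$ be a segment from $x$ to a minimizer, and
let $w$ be a parallel unit field along it. Vary $\gamma$ by
exponentiating the field $(1-(1-\lambda)s/t)w$. Since the curvature is
nonnegative, the second variation of $\frac12\int\abs{\gamma'}^2$ is at
most $(1-\lambda)^2/t$. So in the direction $w(0)$ the function
$\tilde f_i$ has an upper support function with second derivative at
most $\lambda^2\kappa+(1-\lambda)^2/t$. For $\lambda=(1+t\kappa)^{-1}$
this equals $\kappa'$; for $\kappa=\infty$ the endpoint is kept fixed.
This proves the assertion.

\medskip
By iteration, every $\kappa>0$ is admissible. The same holds with $-u$
in place of $u$. Now suppose that the centres of our balls lie over
$A(a,1)$, and fix $\kappa>0$. By compactness there are $\ell>0$ and a
finite $\ell/4$-net $\{z_j\}$ of the ball of radius $5t$, with
$\kappa$-concave approximations $f_{ij}$ of $u$ on $B(z_j,\ell)$. Let
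\[ f_i(x)=\min\bigl\{f_{ij}(x)+\lambda_i\,d(z_j,x)^2;\
d(z_j,x)<\ell\bigr\}.\]
If $\lambda_i\to0$ slowly enough, only terms with $d(z_j,x)\le\ell/2$
attain the minimum. Then $f_i$ is $(\kappa+2\lambda_i)$-concave and
converges uniformly to $u$. After smoothing, we have $2\kappa$-concave
functions $f_i\to u$ and, likewise, $h_i\to-u$ on the ball of radius
$4t$.

Follow the geodesic in the direction of the negative gradient for a
short fixed time. Semiconcavity then shows that
$\abs{\nabla f_i+\nabla h_i}\to0$ and $\abs{\nabla f_i}\le1+o(1)$,
uniformly on the ball of radius $3t$. Following a segment towards $z_+$
instead gives $\abs{\nabla f_i}\ge1-o(1)$. By Lemma \ref{pair}, the
average of $\scal$ over the ball of radius $t$ is at most
$C\kappa(\kappa+1/t)+o(1)$.

Here $\kappa$ was arbitrary, and so was the sequence of centres. Thus
these averages tend to $0$ uniformly. By Lemma \ref{aver}, the same is
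true for the balls of radius $t/3$ in $M_i$ with centres in $A(a,1)$. A
bounded number of them covers $A(a,1)$.
\end{proof}

Lemma \ref{last} and \eqref{core} give
$\limsup_i\Theta(p,r_i)\le C\sqrt a$ for every $a$, with $C$
independent of $a$. So $\Theta(p,r_i)\to0$, and $M$ is flat by Theorem
\ref{gap}. This contradiction proves Theorem \ref{main}.

\begin{remark}
Every surface of nonnegative curvature is Ricci pinched, so the
hypothesis $m\ge3$ is necessary. Our method does not decide whether the
sign of the sectional curvature can be dropped from Theorem \ref{main}
when $m\ge4$. In Theorem \ref{gap} it cannot be weakened to $\Ric\ge0$,
as the Eguchi--Hanson metric shows.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Abr} U.~Abresch, {\em \"Uber das Gl\"atten Riemannscher
Metriken}, Habilitationsschrift, Bonn, 1988.
\bibitem{BG} V.~Berestovskii, L.~Guijarro, A metric characterization of
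Riemannian submersions, Ann. Global Anal. Geom. 18 (2000).
\bibitem{BB} M.~Berger, R.~Bott, Sur les vari\'et\'es \`a courbure
strictement positive, Topology 1 (1962).
\bibitem{Bor} A.~Borel, {\em Seminar on transformation groups}, Ann. of
Math. Studies 46, 1960.
\bibitem{BS} S.~Brendle, R.~Schoen, Sphere theorems in geometry, Surv.
Differ. Geom. 13 (2009).
\bibitem{BGP} Yu.~Burago, M.~Gromov, G.~Perelman, A.~D.~Alexandrov
spaces with curvature bounded below, Russian Math. Surveys 47 (1992).
\bibitem{Bus} P.~Buser, A note on the isoperimetric constant, Ann. Sci.
\'Ecole Norm. Sup. 15 (1982).
\bibitem{CL} P.-Y.~Chan, M.-C.~Lee, Gap theorems in Riemannian geometry
using Ricci flow, preprint, 2023.
\bibitem{CFG} J.~Cheeger, K.~Fukaya, M.~Gromov, Nilpotent structures
and invariant metrics on collapsed manifolds, J. Amer. Math. Soc. 5
(1992).
\bibitem{CG} J.~Cheeger, D.~Gromoll, On the structure of complete
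manifolds of nonnegative curvature, Ann. of Math. 96 (1972).
\bibitem{CZ} B.-L.~Chen, X.-P.~Zhu, Complete Riemannian manifolds with
pointwise pinched curvature, Invent. Math. 140 (2000).
\bibitem{CLN} B.~Chow, P.~Lu, L.~Ni, {\em Hamilton's Ricci flow}, Amer.
Math. Soc., 2006.
\bibitem{Col} T.~Colding, Ricci curvature and volume convergence, Ann.
of Math. 145 (1997).
\bibitem{DSS1} A.~Deruelle, F.~Schulze, M.~Simon, Initial stability
estimates for Ricci flow and three dimensional Ricci-pinched manifolds,
preprint, 2022.
\bibitem{DSS2} A.~Deruelle, F.~Schulze, M.~Simon, On the Hamilton--Lott
conjecture in higher dimensions, preprint, 2024.
\bibitem{Dre} G.~Drees, Asymptotically flat manifolds of nonnegative
curvature, Differential Geom. Appl. 4 (1994).
\bibitem{FIKLN} C.~Fefferman, S.~Ivanov, Y.~Kurylev, M.~Lassas,
H.~Narayanan, Reconstruction and interpolation of manifolds I, Found.
Comput. Math. 20 (2020).
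\bibitem{Fuk} K.~Fukaya, A boundary of the set of the Riemannian
manifolds with bounded curvatures and diameters, J. Differential Geom.
28 (1988).
\bibitem{GW79} R.~Greene, H.~Wu, $C^\infty$ approximations of convex,
subharmonic, and plurisubharmonic functions, Ann. Sci. \'Ecole Norm.
Sup. 12 (1979).
\bibitem{GW82} R.~Greene, H.~Wu, Gap theorems for noncompact Riemannian
manifolds, Duke Math. J. 49 (1982).
\bibitem{Gro} M.~Gromov, Almost flat manifolds, J. Differential Geom.
13 (1978).
\bibitem{Grove} K.~Grove, Critical point theory for distance functions,
Proc. Sympos. Pure Math. 54, Part 3 (1993).
\bibitem{Ham} R.~Hamilton, Convex hypersurfaces with pinched second
fundamental form, Comm. Anal. Geom. 2 (1994).
\bibitem{HK} G.~Huisken, T.~Koerber, Inverse mean curvature flow and
Ricci-pinched three-manifolds, J. Reine Angew. Math. 814 (2024).
\bibitem{LP} N.~Lebedeva, A.~Petrunin, Curvature tensor of smoothable
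Alexandrov spaces, Geom. Topol. 28 (2024).
\bibitem{LT1} M.-C.~Lee, P.~Topping, Three-manifolds with
non-negatively pinched Ricci curvature, preprint, 2022.
\bibitem{LT2} M.-C.~Lee, P.~Topping, Manifolds with PIC1 pinched
curvature, preprint, 2022.
\bibitem{Lott02} J.~Lott, Collapsing and the differential form
Laplacian: the case of a smooth limit space, Duke Math. J. 114 (2002).
\bibitem{Lott24} J.~Lott, On 3-manifolds with pointwise pinched
nonnegative Ricci curvature, Math. Ann. 388 (2024).
\bibitem{Mil} J.~Milnor, {\em Morse theory}, Ann. of Math. Studies 51,
1963.
\bibitem{Ni} L.~Ni, An optimal gap theorem, Invent. Math. 189 (2012).
\bibitem{NW} L.~Ni, B.~Wu, Complete manifolds with nonnegative
curvature operator, Proc. Amer. Math. Soc. 135 (2007).
\bibitem{Per} G.~Perelman, Proof of the soul conjecture of Cheeger and
Gromoll, J. Differential Geom. 40 (1994).
\bibitem{Pet} A.~Petrunin, An upper bound for the curvature integral,
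St. Petersburg Math. J. 20 (2009).
\bibitem{PRT} A.~Petrunin, X.~Rong, W.~Tuschmann, Collapsing vs.
positive pinching, Geom. Funct. Anal. 9 (1999).
\bibitem{Sch} T.~Schick, Geometry and analysis of boundary-manifolds of
bounded geometry, arXiv preprint, 1998.
\bibitem{Schw} G.~Schwarz, {\em Hodge decomposition: a method for
solving boundary value problems}, Lecture Notes in Math. 1607, 1995.
\bibitem{Ser} J.-P.~Serre, Homologie singuli\`ere des espaces fibr\'es,
Ann. of Math. 54 (1951).
\bibitem{Yam} T.~Yamaguchi, Collapsing and pinching under a lower
curvature bound, Ann. of Math. 133 (1991).
\end{thebibliography}
\end{document}
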